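\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hom}{\mathrm{Hom}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\title[Bowditch representations of surface groups]{Bowditch representations of surface groups in Gromov-hyperbolic spaces: characterizations, dynamics of the mapping class group and stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

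\begin{document}

\begin{abstract}
Bowditch's $BQ$-conditions were introduced for the one-holed torus and later studied on a few other surfaces of low complexity. We extend the theory to every compact orientable surface of Euler characteristic at most $-2$, and to actions on arbitrary geodesic Gromov-hyperbolic spaces. Suppose that simple closed curves act hyperbolically, that no pair of pants fixes a point at infinity, and that only finitely many simple closed curves have length at most $K$. Here $K$ depends only on the surface, the hyperbolicity constant and the boundary lengths. We prove that the action is then simple-stable, and conversely. These representations therefore form an open domain of discontinuity for the mapping class group. The condition on pairs of pants, which is not needed for the one-holed torus, cannot be removed. As an application, a homomorphism from a closed surface group to a word-hyperbolic group is simple-stable exactly when its stabilizer in the mapping class group is finite.
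\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a compact connected oriented surface with $\chi(S)<0$, possibly with boundary, and let $\Gamma=\pi_1(S)$. For a metric space $\X$, we write $\mathfrak X(S,\X)$ for the quotient of $\Hom(\Gamma,\Isom(\X))$ by conjugation, where $\Isom(\X)$ has the compact-open topology. The mapping class group $\Mod(S)$ acts on $\mathfrak X(S,\X)$ by precomposition; our mapping classes and isotopies need not fix the boundary pointwise. One of the main problems about this action is to find the open sets on which it is properly discontinuous. The convex-cocompact representations form such a set. They are defined by a condition on all the elements of $\Gamma$, and one may hope to do better by looking only at the set $\Sc$ of isotopy classes of essential, non-peripheral simple closed curves.

Bowditch \cite{Bow98} and Tan, Wong and Zhang \cite{TWZ08} did this for the one-holed torus. A representation $\rho:\Gamma\to\mathrm{SL}(2,\C)$ satisfies their \emph{$BQ$-conditions} if no $\gamma\in\Sc$ has trace in $[-2,2]$ and only finitely many have trace of modulus at most $2$. They showed that these conditions force translation lengths to grow linearly on $\Sc$, and that they define an open domain of discontinuity. Their method combines trace identities with the combinatorics of the Farey tree. It was adapted to the four-holed sphere by Maloni, Palesi and Tan \cite{MPT15}, to the three-holed projective plane by Maloni and Palesi \cite{MP20}, and to $\mathrm{SU}(2,1)$ by Lawton, Maloni and Palesi \cite{LMP25}. Schlich \cite{Sch25b} then found that a coarse inequality can do the work of the trace identities, and treated actions of the one-holed torus group on Gromov-hyperbolic spaces. See \cite{CMS26} for a recent survey.

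All these proofs rely on a tree that organizes the simple closed curves. They leave open whether conditions of Bowditch's type have the same consequences on a general surface, where there is no such tree. We answer this question for all orientable surfaces.

\subsection{Characterizations of Bowditch representations of surface groups}

Let $\X$ be a geodesic $\delta$-hyperbolic space, with $\delta>0$. The \emph{stable length} of an isometry $g$ is $\ell(g)=\lim\frac1n d(x,g^nx)$, and $g$ is \emph{hyperbolic} if $\ell(g)>0$. For a representation $\rho$ we put $\ell_\rho(\gamma)=\ell(\rho(\gamma))$. We let $B(\rho)$ be the largest value of $\ell_\rho$ on a component of $\partial S$, with $B(\rho)=0$ if $S$ is closed. A \emph{pair of pants of $S$} is a component of $S$ cut along a pants decomposition. It is \emph{irreducible} for $\rho$ if the image of its fundamental group fixes no point of $\partial\X$.

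Fix a hyperbolic metric on $S$ with geodesic boundary, and let $\|\gamma\|$ be the length of the geodesic in the class $\gamma$. Fix a point $o\in\X$ and a bounded subset $\mathcal D$ of the universal cover $\widetilde S$ meeting each $\Gamma$-orbit exactly once. The \emph{orbit map} $\phi_\rho:\widetilde S\to\X$ sends $g\mathcal D$ to $\rho(g)o$. The next definition is the analogue for surfaces of Minsky's primitive stability \cite{Min13}. It does not depend on these choices.

\begin{Definition}
The representation $\rho$ is \emph{simple-stable} if there is $C>0$ such that
\[ d(\phi_\rho(p),\phi_\rho(q))\geq \tfrac1C\, d(p,q)-C \]
whenever $p$ and $q$ lie on the same lift of the geodesic representative of a curve in $\Sc$.
\end{Definition}

\begin{Theorem}\label{thm:main}
Suppose that $\chi(S)\leq-2$. There is a constant $\kappa(S)$ with the following property. Let $\X$ be a geodesic $\delta$-hyperbolic space, let $\rho:\Gamma\to\Isom(\X)$ be a representation, and put $K=\kappa(S)(\delta+B(\rho))$. Then the four conditions below are equivalent.
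\begin{enumerate}[label=\textup{(BQ\alph*)}]
\item\label{a} Every $\gamma\in\Sc$ has hyperbolic image, every pair of pants of $S$ is irreducible, and the set $\{\gamma\in\Sc\mid\ell_\rho(\gamma)\leq K\}$ is finite.
\item\label{b} Every $\gamma\in\Sc$ has hyperbolic image, and $\{\gamma\in\Sc\mid\ell_\rho(\gamma)\leq K'\}$ is finite for every $K'$.
\item\label{c} There are $C>0$ and $D\geq0$ such that $\ell_\rho(\gamma)\geq\frac1C\|\gamma\|-D$ for all $\gamma\in\Sc$.
\item\label{d} The representation $\rho$ is simple-stable.
\end{enumerate}
We then call $\rho$ a \emph{Bowditch representation}.
\end{Theorem}

\begin{Remark}
\begin{enumerate}[label=\arabic*.]
\item The space $\X$ need not be proper or have the visibility property, and $\rho$ need not be discrete or faithful. Boundary curves may have images of any type.
\item For the one-holed torus, Schlich needs no hypothesis on pairs of pants. In this form her theorem does not extend to all surfaces: in genus three, no value of $\kappa$ allows this hypothesis to be dropped from \ref{a} (Proposition \ref{prop:ex-pants}).
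\item The constant $\kappa(S)$ must depend on $S$ (Proposition \ref{prop:ex-genus}). Our proof gives a computable value, which we have not tried to optimize.
\item For a closed surface and $\rho:\Gamma\to\mathrm{SL}(2,\C)$, condition \ref{a} can be read on traces. No simple curve has trace in $[-2,2]$; the commutator of two generators of a pair of pants never has trace $2$; and only finitely many simple curves have trace of modulus below a constant depending on the genus.
\end{enumerate}
\end{Remark}

For the one-holed torus, the equivalence of the $BQ$-conditions with stability is due to Lee and Xu \cite{LX20} and to Series \cite{Ser19} in $\mathrm{PSL}(2,\C)$, and to Schlich \cite{Sch22,Sch25b} in Gromov-hyperbolic spaces. For the four-holed sphere, Schlich \cite{Sch25a} proved that \ref{c} and \ref{d} are equivalent. To our knowledge, none of \ref{a}, \ref{b}, \ref{c} was known to imply \ref{d} in this generality on a larger surface. Closed surface groups do have simple-stable representations in rank one that are not convex-cocompact, by work of Remfort-Aurat \cite{Rem26} and of Minsky and Wang \cite{MW26}. We do not address whether there are any in $\mathrm{PSL}(2,\C)$.

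\subsection{Dynamics of the mapping class group}

Conditions \ref{a} and \ref{b} are not visibly open. Once Theorem \ref{thm:main} is known, Minsky's argument from \cite{Min13} applies to them.

\begin{Theorem}\label{thm:dynamics}
Suppose that $\chi(S)\leq -2$. The Bowditch representations form an open $\Mod(S)$-invariant subset of $\mathfrak X(S,\X)$, on which $\Mod(S)$ acts properly discontinuously.
\end{Theorem}

\subsection{Stabilizers}

When the target is a word-hyperbolic group acting on a Cayley graph, Theorem \ref{thm:dynamics} has a strong converse.

\begin{Theorem}\label{thm:groups}
Let $S$ be closed, let $G$ be a word-hyperbolic group, and let $\rho:\Gamma\to G$ be a homomorphism. Then $\rho$ is a Bowditch representation if and only if its $G$-conjugacy class has finite stabilizer in $\Mod(S)$.
\end{Theorem}

By work of Thurston and Bonahon \cite{Bon86}, a surface subgroup of a closed hyperbolic $3$-manifold group is quasi-convex or is a virtual fibre. Part of this alternative holds in every word-hyperbolic group.

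\begin{Corollary}\label{cor:fibre}
Let $S$ be closed, and suppose that $\Gamma$ is a subgroup of a word-hyperbolic group $G$. Then one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Some finite index subgroup of $\Gamma$ has infinite index in its normalizer in $G$.
\item For each $k$, the lifts of the closed geodesics of $S$ with at most $k$ self-intersections are mapped to uniform quasi-geodesics of $G$.
\end{enumerate}
\end{Corollary}

\subsection{The main ingredient of the proof}

We work in the coarse setting of \cite{Sch25b} and, like that paper, iterate an inequality with an error of order $\delta$ along a path in the dual graph of a triangulation. There the triangulation is the Farey tessellation. Here it is a triangulation of $\widetilde S$ in which the lifts of a given simple curve are edge paths. The inequality is Lemma \ref{lem:step}. The path can be arbitrarily long, and the main point is that the errors do not add up (Lemma \ref{lem:walk}). This leads to a coarse version of Bers' theorem on short pants decompositions.

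\begin{Proposition}[see Proposition \ref{prop:position}]
Let $\rho$ be any representation and let $\gamma\in\Sc$ satisfy $\ell_\rho(\gamma)>K$. There is a pants decomposition $P$, all of whose curves have $\ell_\rho\leq K$, with the following property. If $\dots,c_0,c_1,\dots$ generate the stabilizers of the successive lifts of $P$ crossed by a lift of $\gamma$, then a uniform quasi-geodesic of $\X$ passes in order through the sets $\{x\mid d(x,\rho(c_i)x)\leq K\}$.
\end{Proposition}

For a closed surface and $\X=\HH^3$, this would follow from Thurston's pleated surfaces or from simplicial hyperbolic surfaces \cite{Bon86}, together with Bers' theorem \cite{Bus92}. That route uses the exponential convergence of geodesics, which a Gromov-hyperbolic space may lack. Thin triangles have been used to find short loops by Ol'shanskii \cite{Ols89} and Delzant \cite{Del95} in hyperbolic groups. They were used for surface group actions by Barnard \cite{Bar13}, under a lower bound on the injectivity radius, and by Bowditch \cite{Bow09}, in an acylindrical setting. These are the closest precedents we know for Section \ref{sec:loops}, where we have no such hypothesis.

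\subsection{Organization of the paper}

Section \ref{sec:prelim} contains the background. In Section \ref{sec:irred} we prove that \ref{d} implies \ref{c}, that \ref{c} implies \ref{b}, and that \ref{b} implies \ref{a}. Section \ref{sec:loops} produces short loops, and Section \ref{sec:pants} turns them into a pants decomposition. Section \ref{sec:stable} completes the proof of Theorem \ref{thm:main}. The other results, and the two examples, are proved in Section \ref{sec:appl}.

\section{Preliminaries on hyperbolic spaces and surfaces}\label{sec:prelim}

General references are \cite{CDP90,BH99} for hyperbolic spaces and \cite{FM12,CB88} for surfaces. When $\rho$ is fixed we write $gx$ for $\rho(g)x$.

\subsection{Triangles and chains}

Put $(a|b)_x=\frac12(d(x,a)+d(x,b)-d(a,b))$. A geodesic triangle maps onto a tripod, isometrically on each side. We call the geodesic space $\X$ \emph{$\delta$-hyperbolic} if the fibres of all these maps have diameter at most $\delta$, and if
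\begin{equation}\label{eq:four}
(a|c)_x\geq\min\{(a|b)_x,(b|c)_x\}-\delta\qquad\text{for all }a,b,c,x\in\X.
\end{equation}
The other usual definitions imply this one after $\delta$ is multiplied by a universal constant. If $m$ is the midpoint of $[a,b]$, the tripod of the triangle $(a,b,x)$ shows that
\begin{gather}
(a|b)_x\leq d(x,[a,b])\leq(a|b)_x+\delta,\label{eq:prod}\\
d(x,m)\leq\max\{d(x,a),d(x,b)\}-\tfrac12d(a,b)+\delta.\label{eq:mid}
\end{gather}

The \emph{Morse lemma} says that a quasi-geodesic segment is at bounded Hausdorff distance from any geodesic with the same endpoints. We use two standard consequences. First, $(a|c)_b$ is bounded when $a,b,c$ occur in this order on a quasi-geodesic. Second, if the corresponding endpoints of two quasi-geodesic segments are at bounded distance, there is a non-decreasing map between their parameter intervals that pairs points at bounded distance. The bounds depend only on $\delta$ and on the given constants.

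The next lemma is Frink's chain argument \cite{Fri37}.

\begin{Lemma}\label{lem:chain}
Fix $x\in\X$ and put $q(a,b)=2^{-(a|b)_x/2\delta}$. For $n\geq1$ and $a_0,\dots,a_n\in\X$, we have $q(a_0,a_n)\leq2\sum_{i=1}^nq(a_{i-1},a_i)$.
\end{Lemma}

\begin{proof}
We use induction on $n$. Let $s$ be the sum. Choose $k$ so that the terms before the $k$-th add up to at most $s/2$, and so do the terms after it. Then $q(a_0,a_{k-1})$, $q(a_{k-1},a_k)$ and $q(a_k,a_n)$ are at most $s$, where the first is omitted if $k=1$ and the last if $k=n$. At most two applications of \eqref{eq:four} give $q(a_0,a_n)\leq2s$.
\end{proof}

\begin{Lemma}[Local-to-global]\label{lem:local}
If $(x_{i-1}|x_{i+1})_{x_i}\leq R$ and $d(x_i,x_{i+1})\geq2R+3\delta$ for all $i$, then $d(x_0,x_n)\geq n\delta$.
\end{Lemma}

\begin{proof}
If $(x_0|x_i)_{x_{i-1}}\leq R+\delta$, then $(x_0|x_{i-1})_{x_i}\geq R+2\delta$, and \eqref{eq:four} gives $(x_0|x_{i+1})_{x_i}\leq R+\delta$. So the last inequality holds for all $i\geq0$. It implies $d(x_0,x_{i+1})\geq d(x_0,x_i)+\delta$.
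\end{proof}

\subsection{Isometries}

Every isometry $g$ satisfies $k\ell(g)\leq d(x,g^kx)$ for all $x$ and all $k\geq 0$. It also satisfies $\inf_xd(x,gx)\leq\ell(g)+16\delta$ \cite[Chapter 10, Proposition 6.4]{CDP90}. We call $x$ \emph{almost minimal} for $g$ if $d(x,gx)\leq\ell(g)+17\delta$.

\begin{Lemma}\label{lem:axis}
Suppose that $\ell(g)\geq34\delta$ and that $x$ is almost minimal for $g$. Let $\alpha:\R\to\X$ be the concatenation of the segments $g^k[x,gx]$, parametrized by arc length. Then
\begin{equation}\label{eq:qg}
\tfrac12|t-s|-34\delta\leq d(\alpha(s),\alpha(t))\leq|t-s|\qquad\text{for all } s,t.
\end{equation}
\end{Lemma}

\begin{proof}
Put $L=d(x,gx)\geq 34\delta$. The interval between $s$ and $t$ lies in the union of $k\leq|t-s|/L+2$ consecutive segments. The ends of this union are at distance at least $k\ell(g)\geq kL-17k\delta$. Hence $d(\alpha(s),\alpha(t))\geq|t-s|-17k\delta$, which gives \eqref{eq:qg}.
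\end{proof}

The orbits of a hyperbolic isometry $h$ are quasi-geodesics. Their endpoints $h^+$ and $h^-$ are the only fixed points of $h$ in $\partial\X$.

\begin{Lemma}\label{lem:isom}
Let $h$ be hyperbolic and let $o\in\X$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $K$, the set $\{x\mid d(x,hx)\leq K\}$ lies in a bounded neighbourhood of $\langle h\rangle o$.
\item If an isometry $g$ fixes $h^+$, then $d(h^ko,gh^ko)$ is bounded for $k\geq0$.
\item If $h'$ is hyperbolic and $h'^+\neq h^+$, then $(h^jo|h'^ko)_o$ is bounded for $j,k\geq0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $y$ be a point of $\langle h\rangle o$ nearest to $x$, so that $h^ky$ is nearest to $h^kx$. The orbit is quasi-convex. So for some $k$ independent of $x$, the segment $[x,h^kx]$ passes at bounded distance from $y$. This segment has length at most $kK$.

(ii) The quasi-geodesic rays $(h^ko)$ and $(gh^ko)$ have the same endpoint, so they are at bounded Hausdorff distance. The distances from $o$ to $h^ko$ and to $gh^ko$ differ by at most $d(o,go)$. By the Morse lemma these two points are at bounded distance.

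(iii) Otherwise, subsequences of the two rays would define the same point of $\partial\X$.
\end{proof}

\subsection{Pairs of pants}\label{subsec:arcs}

The boundary components of a pair of pants $W$ are its \emph{cuffs}. A generating pair of $\pi_1(W)$ is \emph{standard} if it is represented by two simple loops that meet only at the base point. Since $\Mod(W)$ is finite, there are finitely many standard pairs up to conjugation.

Let $L$ be a lift of an essential simple closed curve, with stabilizer $\langle c\rangle$. We say that $u,v\in L$ are \emph{at most one period apart} if $v$ lies in the arc of $L$ from $c^{-1}u$ to $cu$.

Consider an essential simple arc in $W$. Lift it to an arc from $u\in L$ to $u'\in L'$, where $L$ and $L'$ are boundary lines of $\widetilde W$ with stabilizers $\langle c\rangle$ and $\langle c'\rangle$. There are two cases.
\begin{enumerate}[label=(A\arabic*)]
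\item\label{A1} The arc joins two different cuffs. Then $(c,c')$ is a standard pair.
\item\label{A2} Both ends lie on the same cuff. Closing the arc along this cuff gives an element $g$ such that $gL=L'$, the pair $(c,g)$ is standard, and $gu$ and $u'$ are at most one period apart.
\end{enumerate}

\section{Irreducibility of pairs of pants}\label{sec:irred}

In this section $\chi(S)\leq-2$, and $T_c$ is the Dehn twist along $c$.

\begin{Proposition}\label{prop:easy}
For any value of $K$, we have \ref{d} $\Rightarrow$ \ref{c} $\Rightarrow$ \ref{b} $\Rightarrow$ \ref{a}.
\end{Proposition}

\begin{proof}
Assume \ref{d}. Apply the definition to points $p$ and $\gamma^np$ on the axis of $\gamma$, and let $n\to\infty$. This gives \ref{c} with $D=0$.

Assume \ref{c}. The finiteness in \ref{b} is clear. Let $c\in\Sc$, and choose $\beta\in\Sc$ with intersection number $m=i(\beta,c)>0$. Since $i(T_c^k\beta,\beta)=|k|m^2$, the length $\|T_c^k\beta\|$ grows linearly with $k$. The curve $T_c^k\beta$ is represented by a product $g_1c^{\pm k}\cdots g_mc^{\pm k}$ in which the $g_j$ do not depend on $k$. If $\ell_\rho(c)$ were zero, we would get $\ell_\rho(T_c^k\beta)=o(k)$, contrary to \ref{c}.

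Assume \ref{b}, and suppose that the group of a pair of pants $W$ fixes $\xi\in\partial\X$. Since $\chi(S)\leq-2$, some cuff $c$ of $W$ is glued to a different pair of pants $W'$ of the decomposition. In the four-holed sphere $W\cup_cW'$, take a simple curve $\beta$ that meets $c$ twice essentially. It is represented by $gg'$ with $g\in\pi_1(W)$ and $g'\in\pi_1(W')$. The elements $c^{-k}gc^kg'$ represent its images under powers of $T_c$, so they give distinct curves of $\Sc$. As $\rho(c)$ is hyperbolic and fixes $\xi$, we may orient $c$ so that $\xi=\rho(c)^+$. By Lemma \ref{lem:isom}(ii), $d(o,c^{-k}gc^ko)$ is bounded for $k\geq0$. So infinitely many curves of $\Sc$ have bounded $\ell_\rho$, a contradiction.
\end{proof}

\section{Short loops on a triangulated surface}\label{sec:loops}

In this section and in Section \ref{subsec:bers}, $\Sigma$ is a compact connected oriented surface with $\chi(\Sigma)<0$, and $\rho:\pi_1(\Sigma)\to\Isom(\X)$ is arbitrary. We write $B=B(\rho)$. We assume that we are in one of two situations.
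\begin{enumerate}[label=(\Roman*)]
\item\label{I} An essential non-peripheral simple closed curve $\gamma$ is given, with $\ell_\rho(\gamma)\geq34\delta$.
\item\label{II} No curve is given, and $\partial\Sigma\neq\emptyset$.
\end{enumerate}
The second situation is needed only for Theorem \ref{thm:groups}.

\subsection{An equivariant map}

Take one vertex on each component of $\partial\Sigma$ and, in situation \ref{I}, one vertex on $\gamma$. Complete $\partial\Sigma$ and $\gamma$ to a triangulation with these vertices only. Loops and multiple edges are allowed, but no edge may be a null-homotopic loop. Thus the triangles of the universal cover $\widetilde\Sigma$ are embedded. The number $N$ of triangles of $\Sigma$ is bounded in terms of $\chi(\Sigma)$. We regard the triangles as affine, and all paths below are piecewise linear.

We define a $\rho$-equivariant map $f:\widetilde\Sigma\to\X$, making all choices equivariantly. Each vertex lies on a lift of $\gamma$ or of a boundary curve. Send it to an almost minimal point for a generator of the stabilizer of this lift. Send each edge to a geodesic segment, at constant speed. The image of a boundary edge has length at most $B+17\delta$. The image of a lift of $\gamma$, parametrized by arc length, satisfies \eqref{eq:qg}.

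For a triangle $\Delta$ of $\widetilde\Sigma$, let $Y_\Delta$ be the tripod of the geodesic triangle $f(\partial\Delta)$. We extend the map $\partial\Delta\to Y_\Delta$ to a continuous map $\pi:\Delta\to Y_\Delta$. To do so, choose on each side a point that is sent to the centre of $Y_\Delta$. These three points span a central triangle, possibly degenerate, which we send to the centre. On each of the three remaining corners, we make $\pi$ constant along the segments parallel to the adjacent side of the central triangle. Every fibre of $\pi$ is then path connected and meets $\partial\Delta$. For $p$ in the interior of $\Delta$, put $f(p)=f(p')$ for some $p'\in\partial\Delta$ in the same fibre.

The image under $f$ of a fibre has diameter at most $\delta$. Any two points of $Y_\Delta$ lie in the image of one side, so
\begin{equation}\label{eq:tripod}
d(f(p),f(q))\leq d(\pi(p),\pi(q))+2\delta\qquad\text{for }p,q\in\Delta.
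\end{equation}
The map $f$ need not be continuous. However, by \eqref{eq:tripod},
\begin{equation}\label{eq:nbhd}
\text{every $p\in\widetilde\Sigma$ has a neighbourhood whose image lies within $3\delta$ of $f(p)$.}
\end{equation}

\begin{Definition}
The \emph{size} of a path in $\widetilde\Sigma$ is the diameter of its image under $f$. The size of a path in $\Sigma$ is the size of a lift. A closed curve has size at most $R$ if the loop going once around it has size at most $R$, for every starting point. For $p,q\in\widetilde\Sigma$, we let $D(p,q)$ be the infimum of the sizes of the paths from $p$ to $q$.
\end{Definition}

Size is subadditive under concatenation, so $D$ is an invariant pseudo-distance. A closed curve of size at most $R$ has $\ell_\rho\leq R$.

\subsection{Walking across the triangles}

\begin{Lemma}\label{lem:step}
Let $\Delta$ be a triangle with vertices $a,b,c$. Let $p\in[a,b]$ be such that $\pi(p)$ lies on the leg of $a$, at distance $t>0$ from the centre, and let $p'\in[a,c]$ be the point in the same fibre. If $d(x,f(p))\leq3\delta$, then
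\[ d(x,f(p'))\leq4\delta\qquad\text{and}\qquad (f(b)|f(c))_x\geq t-4\delta. \]
\end{Lemma}

\begin{proof}
The first inequality is clear. Let $\lambda_b$ and $\lambda_c$ be the lengths of the legs of $b$ and $c$. Then $d(x,f(b))\geq t+\lambda_b-3\delta$ and $d(x,f(c))\geq t+\lambda_c-4\delta$, while $d(f(b),f(c))=\lambda_b+\lambda_c$.
\end{proof}

Iterating the first inequality would lose $\delta$ in each triangle. The second one lets us recover this loss at every step.

Let $Z\subset\Sigma$ consist of the vertices and of one point in the central fibre of each triangle, and let $\widetilde Z$ be its preimage in $\widetilde\Sigma$. Put
\[ T=2\delta\log_2(400N),\qquad R_0=T+B+100\delta. \]

\begin{Lemma}\label{lem:walk}
For every $p\in\widetilde\Sigma$, either $D(p,z)\leq R_0$ for some $z\in\widetilde Z$, or $D(p,gp)\leq R_0$ for some $g\neq1$.
\end{Lemma}

\begin{proof}
Follow the fibre of $p$ to a point $p_0$ on an edge $e_0=[a_0,b_0]$. Then $D(p,p_0)\leq\delta$. Put $x=f(p_0)$. We construct edges $e_i=[a_i,b_i]$ and points $p_i\in e_i$ with
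\begin{equation}\label{eq:near}
d(x,f(p_i))\leq3\delta.
\end{equation}
Suppose that $e_{i-1}$ and $p_{i-1}$ have been constructed. If $e_{i-1}$ is not a boundary edge, let $\Delta_i$ be the triangle adjacent to it other than $\Delta_{i-1}$; for $i=1$ take either triangle. Let $y_i\in Y_{\Delta_i}$ be the image of $p_{i-1}$, and let $t_i$ be its distance to the centre. We stop in any of the following cases, tested in this order:
\begin{enumerate}[label=(\arabic*)]
\item $e_{i-1}$ is a boundary edge;
\item $t_i<T$;
\item there are $j<i$ and $g\in\pi_1(\Sigma)$ with $g\Delta_j=\Delta_i$ and $d(gy_j,y_i)\leq\delta$.
\end{enumerate}

\emph{The inductive step.} Suppose that we do not stop. The point $y_i$ lies on the leg of one endpoint of $e_{i-1}$. Keep this endpoint, and replace the other one by the third vertex of $\Delta_i$. This defines $e_i=[a_i,b_i]$, with $a_i=a_{i-1}$ or $b_i=b_{i-1}$.

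Modulo $\pi_1(\Sigma)$ there are $3N$ legs. On each of them, the points $y_1,\dots,y_i$ are more than $\delta$ apart, and they are at distance at least $T$ from the centre. Therefore
\[ \sum_{j=1}^i2^{-(t_j-4\delta)/2\delta}\leq 12N\,2^{-T/2\delta}\sum_{k\geq0}2^{-k/2}\leq\frac18. \]
Apply Lemma \ref{lem:chain} to the sequence $f(a_j)$, keeping only the steps at which the vertex $a_j$ changes. By Lemma \ref{lem:step} and the sum above, either $a_i=a_0$ or $(f(a_0)|f(a_i))_x\geq4\delta$. The same holds for $b_0$ and $b_i$. On the other hand $x$ lies on $f(e_0)$, so $(f(a_0)|f(b_0))_x=0$. At most two applications of \eqref{eq:four} now give
\[ (f(a_i)|f(b_i))_x\leq2\delta. \]
By \eqref{eq:prod}, there is a point $p_i\in e_i$ satisfying \eqref{eq:near}.

Join $p_{i-1}$ to $e_i$ along its fibre, and continue along $e_i$ to $p_i$. The image of this path lies within $7\delta$ of $x$. Hence
\begin{equation}\label{eq:tie}
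D(p_j,p_k)\leq14\delta\quad\text{for all $j,k$ for which these points are defined.}
\end{equation}

\emph{The end of the walk.} The legs have finite length, so the construction stops. In case (1), the point $p_{i-1}$ is at $D$-distance at most $B+17\delta$ from a vertex. In case (2), it is at $D$-distance at most $T+\delta$ from the chosen central point of $\Delta_i$. In both cases \eqref{eq:tie} gives the first alternative.

In case (3) with $g\neq1$, inequality \eqref{eq:tripod} gives $D(gp_{j-1},p_{i-1})\leq3\delta$. Then $D(p,gp)\leq33\delta$ by \eqref{eq:tie}, which is the second alternative.

In case (3) with $g=1$, the triangles $\Delta_j,\dots,\Delta_i$ form a closed walk without backtracking in the dual graph. This walk contains an embedded cycle. The cycle bounds a disc in $\widetilde\Sigma$, and the disc contains a vertex $v$, which must be interior. So we are in situation \ref{I}, and $v$ lies on a lift of $\gamma$. This lift leaves the disc in both directions. It therefore contains two edges $e_k$ and $e_l$ of the walk, one on each side of $v$. By \eqref{eq:near} we have $d(f(p_k),f(p_l))\leq6\delta$. By \eqref{eq:qg}, the arc of the lift from $p_k$ to $p_l$ has size at most $80\delta$. It contains $v$, so $D(p,v)\leq95\delta$.
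\end{proof}

\subsection{A short loop at every point}

A \emph{lasso} based at $p\in\Sigma$ is a path from $p$ that is embedded, except that its last point coincides with an earlier one, and whose closed part is not null-homotopic.

\begin{Proposition}\label{prop:lasso}
Every point of $\Sigma$ is the base of a lasso of size at most $C_0(\delta+B)$, where $C_0$ depends only on $\chi(\Sigma)$.
\end{Proposition}

\begin{proof}
Let $p\in\widetilde\Sigma$ and put $M=(8|Z|+13)R_0$. Suppose that $D(p,gp)>M$ for all $g\neq1$. By \eqref{eq:nbhd}, a path from $p$ to one of its translates can be cut into pieces of size at most $6\delta$. So there are points $q_j$, for $1\leq j\leq|Z|+1$, with
\[ 4jR_0\leq D(p,q_j)\leq(4j+1)R_0. \]
If $D(q_j,gq_j)\leq R_0$ for some $g\neq1$, then $D(p,gp)\leq M$. Hence Lemma \ref{lem:walk} gives points $z_j\in\widetilde Z$ with $(4j-1)R_0\leq D(p,z_j)\leq(4j+2)R_0$. These points are distinct, and two of them lie in the same orbit. This again gives $g\neq1$ with $D(p,gp)\leq M$, a contradiction.

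So $p$ is joined to a nontrivial translate by a path of size at most $M+\delta$. After erasing loops, this path is embedded in $\widetilde\Sigma$. Project it to $\Sigma$ and stop at its first self-intersection.
\end{proof}

\section{Short pants decompositions}\label{sec:pants}

\subsection{A coarse version of Bers' theorem}\label{subsec:bers}

We keep the notation of Section \ref{sec:loops}.

\begin{Lemma}\label{lem:cut}
Let $R\geq\max\{C_0(\delta+B),6\delta\}$. Let $W$ be a component of $\Sigma$ cut along a possibly empty family of disjoint essential simple closed curves. Suppose that $\chi(W)<0$ and that each boundary curve of $W$ has size at most $R$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $W$ is not a pair of pants, its interior contains a simple closed curve of size at most $160R$ which is essential and non-peripheral in $W$. In situation \ref{I}, it can be taken transverse to $\gamma$.
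\item If $W$ is a pair of pants, the two elements of some standard pair of $\pi_1(W)$ move a common point of $\X$ by at most $30R$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Every point of $W$ is the base of a lasso in $W$ of size at most $2R$. Indeed, follow the lasso of Proposition \ref{prop:lasso}; if it reaches $\partial W$, stop there and go once around that boundary curve.

For $p\in\widetilde W$, each such lasso based at the projection of $p$ defines a nontrivial element of $\pi_1(W)$. This element lies in a unique maximal cyclic subgroup. Let $\mathcal C(p)$ be the set of subgroups obtained in this way. The map $\mathcal C$ is equivariant. If it were single-valued and locally constant, then $\pi_1(W)$ would have a nontrivial normal cyclic subgroup, which is false. So there are two such lassos, with base points equal or joined by an embedded arc of size at most $6\delta$, that define non-commuting elements.

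Let $U$ be the union of these two lassos and this arc. It is a finite connected graph. It is also a union of embedded arcs $\alpha_1,\dots,\alpha_k$ of size at most $2R$, with $k\leq7$, which we order so that each arc meets the union of the previous ones. We subdivide $U$ so that every $\alpha_j$ is a subgraph.

We build a spanning tree $Y$ of $U$. Start with $\alpha_1$, and take one of its vertices as the root. For $j\geq2$, each component of $\alpha_j\setminus(\alpha_1\cup\dots\cup\alpha_{j-1})$ is an arc attached to the previous union at one or both of its ends. Add it to the tree, omitting one edge if it is attached at both ends. In $Y$, every point is joined to the root by at most $7$ subarcs of the $\alpha_j$. So every path in $Y$ has size at most $28R$, and the loop at the root defined by an edge of $U\setminus Y$ has size at most $30R$.

These loops generate $\pi_1(U)$, whose image in $\pi_1(W)$ is not abelian. So two of them, defined by edges $e$ and $e'$, represent non-commuting elements $g$ and $h$. These elements generate a free group of rank two. Let $V$ be a thin regular neighbourhood of $Y\cup e\cup e'$, pushed slightly into the interior of $W$. Then $\chi(V)=-1$, and $\pi_1(V)$ injects into $\pi_1(W)$. Thus $V$ is a one-holed torus or a pair of pants.

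Each boundary curve of $V$ runs close to a closed path in $Y\cup e\cup e'$ that crosses $e$ and $e'$ at most four times in total. The cycle in $Y\cup e$ is also such a path. From any starting point, such a path consists of at most five paths in $Y$ and five subarcs of $e$ or $e'$, so its size is at most $150R$. By \eqref{eq:nbhd}, all sufficiently close curves have size at most $160R$. This leaves room to make them transverse to $\gamma$.

If $V$ is a one-holed torus, the cycle in $Y\cup e$ is non-separating. Then $W$ is not a pair of pants, and (i) holds. Suppose that $V$ is a pair of pants. If one of its boundary curves is non-peripheral in $W$, then again $W$ is not a pair of pants and (i) holds. Otherwise $W$ is the union of $V$ and three annuli, so it is a pair of pants. Collapsing $Y$ shows that $(g,h)$ is a standard pair. Both elements move the image of a lift of the root by at most $30R$, which is (ii).
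\end{proof}

\begin{Proposition}\label{prop:bers}
There is a constant $\kappa\geq34$, depending only on $\chi(\Sigma)$, such that $\Sigma$ has a pants decomposition by curves of size at most $\kappa(\delta+B)$, transverse to $\gamma$ in situation \ref{I}. Moreover, each of its pairs of pants has a standard pair whose elements move a common point of $\X$ by at most $\kappa(\delta+B)$.
\end{Proposition}

\begin{proof}
The boundary curves of $\Sigma$ have size at most $2(B+17\delta)$. Apply Lemma \ref{lem:cut}(i) repeatedly, multiplying $R$ by $160$ each time. After at most $\frac32|\chi(\Sigma)|$ steps, all the components are pairs of pants. Then apply Lemma \ref{lem:cut}(ii).
\end{proof}

For $\Sigma=S$, this $\kappa$ is the constant $\kappa(S)$ of Theorem \ref{thm:main}. From now on $K=\kappa(S)(\delta+B(\rho))$.

\subsection{Minimal position}

The curves of Proposition \ref{prop:bers} may cross $\gamma$ inessentially. We remove these crossings, and keep only the values of $f$ at the remaining ones.

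\begin{Proposition}\label{prop:position}
Let $\rho:\Gamma\to\Isom(\X)$ be any representation, and let $\gamma\in\Sc$ be a geodesic with $\ell_\rho(\gamma)>K$. There are a geodesic pants decomposition $P$ of $S$, whose curves satisfy $\ell_\rho\leq K$, and a $\rho$-equivariant map $F$ from the preimage of $\gamma\cap P$ in $\widetilde S$ to $\X$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $(u_i)_{i\in\Z}$ be the successive points at which a lift of $\gamma$ crosses the preimage of $P$. Then $F(u_i)=\alpha(\theta_i)$, where $\alpha$ satisfies \eqref{eq:qg} and the sequence $(\theta_i)$ is non-decreasing.
\item If two points $u,v$ of the domain of $F$ lie on the same lift of a curve of $P$, at most one period apart, then $d(F(u),F(v))\leq K$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $f$ and $P$ be given by Section \ref{sec:loops} and Proposition \ref{prop:bers}, in situation \ref{I}. Let $F$ be the restriction of $f$ to the preimage of $\gamma\cap P$. Then (i) and (ii) hold, although $P$ need not be geodesic. Since $\ell_\rho(\gamma)>K$, the curve $\gamma$ is not isotopic to a curve of $P$. So it intersects $P$ essentially.

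If $\gamma$ and $P$ are not in minimal position, they bound an innermost bigon, and we push $P$ across it. This deletes two points of $\gamma\cap P$. It changes neither the other points nor the order of their preimages along the lifts of $\gamma$ and of $P$. Properties (i) and (ii) depend only on these orders, so they hold for the restriction of $F$. After finitely many steps, $\gamma$ and $P$ are in minimal position. A homeomorphism isotopic to the identity then carries both to their geodesic representatives, and we transport $F$ by its equivariant lift.
\end{proof}

\section{Stability and proof of Theorem \ref{thm:main}}\label{sec:stable}

In this section $\rho$ satisfies \ref{a} and $\phi=\phi_\rho$. The map $\phi$ is equivariant and coarsely Lipschitz. A \emph{simple axis} is a lift to $\widetilde S$ of the geodesic representative of a curve in $\Sc$. We first show that the images of simple axes do not backtrack, and then that they move at a definite speed.

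\subsection{The images of simple axes do not backtrack}

\begin{Proposition}\label{prop:noback}
There is $R_1$ such that $(\phi(p)|\phi(r))_{\phi(q)}\leq R_1$ whenever $p,q,r$ occur in this order on a simple axis.
\end{Proposition}

\begin{proof}
There are finitely many curves with $\ell_\rho\leq K$, and their images are hyperbolic. For their axes the claim follows from the Morse lemma. So let $\gamma\in\Sc$ satisfy $\ell_\rho(\gamma)>K$, and let $A$ be a lift of $\gamma$. Let $P$, $F$, $u_i$, $\alpha$ and $\theta_i$ be as in Proposition \ref{prop:position}. In this proof, ``bounded'' means bounded independently of $\gamma$ and $i$.

Let $L_i$ be the lift of a curve of $P$ through $u_i$, and let $\langle c_i\rangle$ be its stabilizer. The segment $[u_i,u_{i+1}]$ projects to an essential simple arc in a pair of pants. By Section \ref{subsec:arcs}, it determines a standard pair $(c_i,c_{i+1})$ or $(c_i,g_i)$. Condition \ref{a} leaves finitely many possibilities for $P$. Hence these pairs belong to finitely many conjugacy classes in $\Gamma$, and every application of Lemma \ref{lem:isom} below gives a uniform bound.

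Let $s_i$ be the midpoint of the common perpendicular of $L_i$ and $L_{i+1}$, and put $o_i=\phi(s_i)$. We claim that
\begin{equation}\label{eq:seam}
(F(u_i)|F(u_{i+1}))_{o_i}\quad\text{is bounded.}
\end{equation}
By Proposition \ref{prop:position}(ii), the element $c_i$ moves $F(u_i)$ by at most $K$. By Lemma \ref{lem:isom}(i), $F(u_i)$ is at bounded distance from $c_i^ko_i$ for some $k\in\Z$. Likewise, $F(u_{i+1})$ is at bounded distance from $\langle c_{i+1}\rangle o_i$.

In case \ref{A1}, the elements $c_i$ and $c_{i+1}$ generate the group of an irreducible pair of pants. So they have no common fixed point in $\partial\X$, and \eqref{eq:seam} follows from Lemma \ref{lem:isom}(iii).

In case \ref{A2}, Proposition \ref{prop:position}(ii) gives $d(F(u_{i+1}),g_iF(u_i))\leq K$. So $F(u_{i+1})$ is at bounded distance from $g_ic_i^ko_i$, with the same exponent $k$. By irreducibility, $g_i$ fixes neither $c_i^+$ nor $c_i^-$. Apply Lemma \ref{lem:isom}(iii) to $h=c_i^{\pm1}$ and $h'=g_ihg_i^{-1}$, choosing the sign of $k$. This proves \eqref{eq:seam}.

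By \eqref{eq:seam}, \eqref{eq:prod} and the Morse lemma, there is $\tau_i\in[\theta_i,\theta_{i+1}]$ such that $\alpha(\tau_i)$ is at bounded distance from $o_i$. In $\widetilde S$, the lines $L_i$ and $L_{i+1}$ have no common endpoint. So $[u_i,u_{i+1}]$ contains a point $w_i$ at bounded distance from $s_i$. The points $w_i$ occur in order on $A$, the sequence $(\tau_i)$ is non-decreasing, and $d(\phi(w_i),\alpha(\tau_i))$ is bounded.

Both $w_{i-1}$ and $w_i$ are at bounded distance from $L_i$, and by convexity so is the whole segment between them. Since $\rho(c_i)$ is hyperbolic, $\phi$ maps this segment to a uniform quasi-geodesic. Compare it with $\alpha|_{[\tau_{i-1},\tau_i]}$ by the Morse lemma. Doing this for every $i$, we obtain a non-decreasing map $\tau:A\to\R$ for which $d(\phi(p),\alpha(\tau(p)))$ is bounded. The proposition now follows from the Morse lemma applied to $\alpha$.
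\end{proof}

\subsection{Laminations with bounded image}

The next lemma is an argument of Gottschalk--Hedlund type; compare \cite{CNP13}. It holds for every representation, and the constant $3\delta$ in it does not depend on the bound in the hypothesis.

\begin{Lemma}\label{lem:lamination}
Let $\Lambda$ be a minimal geodesic lamination of $S$ with no closed leaf. Suppose that the sets $\phi(l)$, for $l$ a leaf of the preimage $\widetilde\Lambda$, have uniformly bounded diameter. Then infinitely many $\gamma\in\Sc$ satisfy $\ell_\rho(\gamma)\leq3\delta$.
\end{Lemma}

\begin{proof}
Fix $\tilde o\in\widetilde S$ and $r>\operatorname{diam}S$. For a leaf $l$ of $\widetilde\Lambda$, put
\[ E_l=\{go\mid g\in\Gamma,\ d(g\tilde o,l)<r\}\subset\X. \]
These sets are non-empty, they satisfy $E_{gl}=gE_l$, and $M=\sup_l\operatorname{diam}E_l$ is finite. Choose a leaf $l_0$ and points $y,z\in E_{l_0}$ with $d(y,z)\geq M-\delta$. Let $m$ be the midpoint of $[y,z]$.

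Let $\widetilde J$ be a short open geodesic arc orthogonal to $l_0$ at a fixed point, and let $J$ be its projection to $S$. The inequality defining $E_l$ is strict. So if $\widetilde J$ is short enough, then $y,z\in E_l$ for every leaf $l$ that meets $\widetilde J$.

Suppose that a leaf $l$ meets both $\widetilde J$ and $g\widetilde J$. Then $y$, $z$, $gy$ and $gz$ all belong to $E_l$. By \eqref{eq:mid}, the points $gy$ and $gz$ are within $M-\frac12d(y,z)+\delta$ of $m$. Applying \eqref{eq:mid} to the midpoint $gm$ of $g[y,z]$, we get
\begin{equation}\label{eq:return}
d(m,gm)\leq M-d(y,z)+2\delta\leq3\delta.
\end{equation}
Thus every closed curve made of a leaf segment and a subarc of $J$ has $\ell_\rho\leq3\delta$.

It remains to find infinitely many curves of $\Sc$ of this form. Let $x_0,x_1,\dots$ be the successive points at which a half-leaf crosses $J$. They are distinct, and each has a crossing direction. Suppose that, for every $n$, the directions at $x_0,\dots,x_n$ alternate along $J$. Then no $x_n$ can lie between two earlier points. This is impossible, because the half-leaf is dense in $\Lambda$ and so returns arbitrarily close to the middle one of $x_0,x_1,x_2$. Hence there are $i<j\leq n$ such that $x_i$ and $x_j$ have the same direction and are adjacent in $\{x_0,\dots,x_n\}$. The leaf segment and the subarc of $J$ between them form a simple closed curve $\gamma_J$.

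Now shrink $J$ to a point. The length of the leaf segment tends to infinity, because $\Lambda$ has no closed leaf. Its initial and final unit tangent vectors converge to each other. So $\gamma_J$ is homotopic to a closed geodesic of nearly the same length. Thus $\gamma_J\in\Sc$ for small $J$, and $\|\gamma_J\|\to\infty$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:easy}, it remains to prove that \ref{a} implies \ref{d}. We claim that there is $L>0$ such that
\begin{equation}\label{eq:progress}
d(\phi(p),\phi(q))\geq2R_1+1\quad\text{whenever $p,q$ lie on a simple axis and $d(p,q)=L$.}
\end{equation}

Otherwise, there are arbitrarily long segments of simple axes whose endpoints have images less than $2R_1+1$ apart. By Proposition \ref{prop:noback}, the images of these segments have uniformly bounded diameter. Translate their midpoints into a compact set and pass to a limit. We obtain a complete geodesic of $\widetilde S$ that crosses none of its translates and has bounded image under $\phi$.

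The closure of its projection is a geodesic lamination. By the collar lemma, this lamination is disjoint from $\partial S$. Since $\phi$ is equivariant and coarsely Lipschitz, the lifts of its leaves have images of uniformly bounded diameter. Let $\Lambda$ be a minimal sublamination. If $\Lambda$ is a closed leaf, it is a curve of $\Sc$ whose image is not hyperbolic. If not, Lemma \ref{lem:lamination} gives infinitely many curves with $\ell_\rho\leq3\delta\leq K$. Both conclusions contradict \ref{a}, so \eqref{eq:progress} holds.

Let $p_0,p_1,\dots$ be points spaced $L$ apart on a simple axis. Proposition \ref{prop:noback} and \eqref{eq:progress} give
\[ d(\phi(p_0),\phi(p_{k+1}))\geq d(\phi(p_0),\phi(p_k))+1. \]
So $d(\phi(p_0),\phi(p_k))\geq k$. As $\phi$ is coarsely Lipschitz, $\rho$ is simple-stable.
\end{proof}

\section{Openness, dynamics of $\Mod(S)$, stabilizers and examples}\label{sec:appl}

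\subsection{Openness and proper discontinuity}

\begin{proof}[Proof of Theorem \ref{thm:dynamics}]
Invariance is clear from \ref{b}. For the rest we follow \cite{Min13}. Let $\rho$ be a Bowditch representation. By \ref{d} and the Morse lemma, there are $R$ and $L$ such that, for any points $p,q,r$ spaced $L$ apart on a simple axis,
\[ (\phi_\rho(p)|\phi_\rho(r))_{\phi_\rho(q)}\leq R-\delta,\qquad d(\phi_\rho(p),\phi_\rho(q))\geq2R+4\delta. \]
These quantities involve the distances $d(o,\rho(g)o)$ for only finitely many $g\in\Gamma$. So for all $\rho'$ in a neighbourhood of $\rho$, the same inequalities hold with right-hand sides $R$ and $2R+3\delta$. By Lemma \ref{lem:local}, each such $\rho'$ is simple-stable, and $\ell_{\rho'}(\gamma)\geq\frac\delta L\|\gamma\|$ for all $\gamma\in\Sc$. This proves openness.

The triangle inequality gives a locally uniform bound in the other direction. So for a compact set $\mathcal K$ of classes of Bowditch representations, there is $C$ such that
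\[ \tfrac1C\|\gamma\|\leq\ell_\rho(\gamma)\leq C\|\gamma\|\qquad\text{for all }[\rho]\in\mathcal K,\ \gamma\in\Sc. \]
If $\psi\in\Mod(S)$ and $\psi\mathcal K\cap\mathcal K\neq\emptyset$, then $\|\psi(\gamma)\|\leq C^2\|\gamma\|$ for all $\gamma\in\Sc$. This leaves finitely many possible images for a fixed finite filling family of curves. Such a family has finite stabilizer, so there are finitely many $\psi$.
\end{proof}

\subsection{Representations into word-hyperbolic groups}

We use two standard facts about an element $h$ of infinite order in a word-hyperbolic group $G$ \cite{CDP90,BH99}. It acts hyperbolically on the Cayley graph. Also, $\langle h\rangle$ has finite index in the stabilizer of $h^+$, and hence in the centralizer of $h$.

\begin{proof}[Proof of Theorem \ref{thm:groups}]
A Bowditch representation has finite stabilizer by Theorem \ref{thm:dynamics}. Conversely, suppose that \ref{a} fails. If some $c\in\Sc$ has image of finite order, a nontrivial power of $T_c$ fixes $[\rho]$. So we may assume that all curves of $\Sc$ have hyperbolic image. Two cases remain.

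\emph{Case 1: a pair of pants $W$ is not irreducible.} The group $E=\rho(\pi_1(W))$ fixes a point of $\partial G$ and contains elements of infinite order. So it has a normal infinite cyclic subgroup $\langle z\rangle$ of finite index. No element of $E$ exchanges $z^+$ and $z^-$, so $z$ is central in $E$. Let $c_1,c_2,c_3$ be the cuffs, oriented as the boundary of $W$. After replacing $z$ by a power, we have $z=\rho(c_i)^{k_i}$ with $k_i\neq0$.

Consider $\psi=T_{c_1}^{k_1}T_{c_2}^{k_2}T_{c_3}^{k_3}$, and take the base point outside $W$. Each time a loop crosses $W$, the twists insert $z^{\pm1}$ in its image on entry and $z^{\mp1}$ on exit. These insertions cancel because $z$ is central in $E$. So $\psi$ fixes $[\rho]$. At least one cuff is not isotopic in $S$ to either of the others, so $\psi$ has infinite order.

\emph{Case 2: infinitely many $\gamma\in\Sc$ satisfy $\ell_\rho(\gamma)\leq K$.} Cut $S$ along such a curve, and apply Proposition \ref{prop:bers} in situation \ref{II} to each component. We obtain a pants decomposition containing $\gamma$. Each of its pairs of pants has a standard pair moving a common point of the Cayley graph by at most some $K'$ independent of $\gamma$. Up to conjugation, $G$ contains finitely many pairs of elements with this property.

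Infinitely many pants decompositions arise in this way, and they lie in finitely many $\Mod(S)$-orbits. So there are a pants decomposition $P$ and mapping classes $\psi_1,\psi_2,\dots$ with two properties. The decompositions $\psi_j(P)$ are distinct. For each pair of pants of $P$, the restrictions of the $\rho_j=\rho\circ\psi_j$ to its group are all conjugate in $G$.

View $\Gamma$ as the fundamental group of the graph of groups dual to $P$. Up to conjugation, $\rho_j$ is obtained from $\rho_1$ by twisting along each curve $c$ of $P$ by an element of the centralizer of $\rho_1(c)$. Twisting by a power of $\rho_1(c)$ is precomposition by a power of $T_c$. As $\langle\rho_1(c)\rangle$ has finite index in its centralizer, the classes $[\rho_j]$ lie in finitely many orbits of the group generated by these Dehn twists. After passing to a subsequence, there are products $\tau_j$ of such twists for which the classes $[\rho\circ\psi_j\tau_j]$ are all equal. The elements $\psi_j\tau_j$ are distinct, since they send $P$ to distinct decompositions. So the stabilizer of $[\rho]$ is infinite.
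\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fibre}]
Suppose that (i) fails, and let $\Gamma'$ have finite index in $\Gamma$. The stabilizer of the inclusion $\Gamma'\to G$ is contained in the image of the finite group $N_G(\Gamma')/\Gamma'$ in $\mathrm{Out}(\Gamma')$. By Theorem \ref{thm:groups}, this inclusion is simple-stable.

Primitive closed geodesics with at most $k$ self-intersections fall into finitely many $\Mod(S)$-orbits. By Scott's theorem \cite{Sco78}, every closed geodesic lifts to a simple closed geodesic in some finite cover. Choose such a cover for one geodesic in each orbit. Let $\Gamma'$ be a characteristic subgroup of finite index contained in all the corresponding subgroups. Then the axis of every geodesic with at most $k$ self-intersections is a simple axis for $\Gamma'$. This gives (ii).
\end{proof}

\subsection{Two examples}

\begin{Proposition}\label{prop:ex-pants}
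Let $S$ be closed of genus three, and let $K>0$. There is an action of $\Gamma$ on a $\mathrm{CAT}(-1)$ space which is not a Bowditch representation, although every curve of $\Sc$ is hyperbolic and only finitely many have $\ell_\rho\leq K$.
\end{Proposition}

\begin{proof}
Cut $S$ into a pair of pants $W$ and three one-holed tori $W_i$, glued along curves $c_1,c_2,c_3$ oriented as the boundary of $W$. In the corresponding tree of groups, replace $\pi_1(W)$ by its abelianization $\Z^2$. Let $G$ be the resulting group, $\mathcal T$ its Bass--Serre tree, and $\rho:\Gamma\to G$ the quotient map.

Let $\Z^2$ act on $\R$ so that $c_1,c_2,c_3$ translate by $\varepsilon,\varepsilon,-2\varepsilon$. Give the $W_i$ hyperbolic metrics with geodesic boundaries of lengths $\varepsilon,\varepsilon,2\varepsilon$. Following $\mathcal T$, glue copies of the universal covers $\widetilde W_i$ to copies of $\R$, equivariantly along their boundary lines. The gluings are along complete convex subsets, so the result is a $\mathrm{CAT}(-1)$ space $\X$, on which $G$ acts.

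A curve of $\Sc$ disjoint from the $c_i$ can be isotoped into some $W_i$, where $\ell_\rho$ is its geodesic length. These curves are hyperbolic, and finitely many of them have length at most $K$.

Let $\gamma$ be any other curve of $\Sc$, in minimal position with the $c_i$. Its arcs in the $W_i$ are essential. Each of its arcs in $W$ either joins two different cuffs, or returns to $c_i$ after going once around some $c_j$ with $j\neq i$. In $\Z^2$ we have $c_j\notin\langle c_i\rangle$. So a lift of $\gamma$ defines a path without backtracking in $\mathcal T$. In each period, this path crosses a copy of some $\widetilde W_i$ between two distinct boundary lines. Hence $\ell_\rho(\gamma)$ is at least the smallest distance between two such lines. By the collar lemma, this distance exceeds $K$ when $\varepsilon$ is small.

Finally, $\pi_1(W)$ acts by translations on a geodesic line of $\X$. So $W$ is not irreducible, and $\rho$ is not a Bowditch representation.
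\end{proof}

\begin{Proposition}\label{prop:ex-genus}
Even for closed surfaces and $\X=\HH^3$, the constant $\kappa(S)$ of Theorem \ref{thm:main} cannot be chosen independently of $S$.
\end{Proposition}

\begin{proof}
Let $K>0$. By residual finiteness, a closed fibred hyperbolic $3$-manifold has a finite cover in which all closed geodesics are longer than $K$. Let $\rho$ be the holonomy of a connected fibre $S$ of this cover. Every curve of $\Sc$ is hyperbolic, and none has $\ell_\rho\leq K$. Every pair of pants has a discrete non-elementary image, so it is irreducible. However, the orbit of a curve under the pseudo-Anosov monodromy is infinite, and $\ell_\rho$ is constant on it. So \ref{b} fails.
\end{proof}

\end{document}
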